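# One Tree per Destination: A Tight Logarithmic Approximation for Multicommodity Confluent Flows

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic polynomial-time $O(\log n)$-approximation for minimum-congestion confluent flow with any number of destinations. In this problem, each vertex must forward all traffic for a given destination along a single arc, as in destination-based Internet routing. The ratio is optimal up to a constant factor unless $\mathrm P=\mathrm{NP}$.

Chen, Kleinberg, Lovász, Rajaraman, Sundaram, and Vetta (JACM'07) determined the approximability of the problem for one destination. Applying their algorithm to each of $q$ destinations loses a further factor of $q$. To our knowledge, no polylogarithmic approximation was known in general.

Our main tool is a *prefix-balanced* confluent flow, whose loads have an exponential tail on every prefix cut of a given topological order. We construct one by adapting the scheme behind the recent polynomial-time algorithm for the Győri–Lovász theorem: match terminals to distinct pre-terminals, shift a witness along a cycle until an arc can be deleted, and contract only when forced. Our algorithm also keeps the total cost within a factor of four of the fractional cost.

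## 1 Introduction

A router with an ordinary forwarding table chooses the next hop of a packet from its destination alone. Once two streams with the same destination meet, they stay together, so the traffic for each destination travels along a tree. Such a flow is called *confluent*. The basic optimization problem is to choose one tree per destination so that the most heavily used link, or router, carries as little traffic as possible.

The case of a single destination is well understood. Chen, Rajaraman, and Sundaram [CRS06] analyzed randomized rounding, obtained an $\tilde O(\sqrt n)$-approximation for uniform supplies, and also considered multicommodity variants. Chen et al. [CKL+07] then showed how to turn a splittable flow of node congestion $1$ into a confluent flow of congestion $1+\ln k$, where $k$ is the number of in-neighbors of the destination. They proved that a loss of $H_k$, the $k$-th harmonic number, can be unavoidable. They also proved that approximation within $\frac12\log_2 k$ is NP-hard in directed graphs, where $k$ can be polynomial in the number $n$ of vertices. Later work treated several outgoing arcs per vertex [DSVW07] and nonuniform capacities [SVW15, SV17], again for one destination.

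The routing application that motivates [CKL+07] has many destinations, and here their guarantee is not enough. It bounds the largest load of a tree but says nothing about where the load appears. An arc carrying a tiny fractional amount of each commodity may receive a large load from every tree. Randomized rounding [RT87] avoids this for unsplittable flows because it preserves expected loads and adds them in small pieces. In a confluent flow the pieces merge, and some must reach logarithmic size. Even if expected loads were preserved, a Chernoff bound for pieces of that size would lose almost a second logarithmic factor.

Hajiaghayi, JafariRaviz, Kaviani, and Mohammadkhani [HJKM26] recently gave a polynomial-time algorithm for the Győri–Lovász theorem, and with it for balanced confluent flows in $k$-connected graphs. Their algorithm keeps a *witness* that the instance can still be completed. It matches the terminals to distinct in-neighbors, called pre-terminals, and shifts the witness along a cycle until a secondary edge of some matched pre-terminal can be deleted. A pre-terminal is contracted only when it has one edge left. These operations lose nothing. Error arises only when Hall's condition for the matching fails.

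In this paper, we use that scheme to settle the approximability of the multicommodity problem. We keep changing the terminals so that Hall's condition never fails. All error then comes from transfers of load whose recipients we choose, and this lets us control the loads inside a tree as well as at its root.

### 1.1 Our Results

Formal definitions appear in Section 2. Our main result is the following.

**Theorem 1.** *There is a deterministic polynomial-time $O(\log n)$-approximation for minimum-congestion multicommodity confluent flow in directed graphs, for both arc congestion and node congestion. The ratio does not depend on the number of commodities.*

The hardness result of [CKL+07] shows that this ratio is asymptotically optimal already for one commodity. We derive Theorem 1 from a stronger rounding theorem.

**Theorem 2.** *Let $x_1,\dots,x_q$ be splittable flows for $q$ commodities, each of which sends at most one unit out of any vertex. Let $c\ge0$ be arc costs. In polynomial time one can compute confluent flows $z_1,\dots,z_q$ for the same commodities such that every arc $e$ satisfies*
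$$\sum_j z_j(e)=O\Big(\log n+\sqrt{\log n}\,\sum_j x_j(e)\Big),$$
*and $\sum_j c\cdot z_j\le 4\sum_j c\cdot x_j$.*

**Prefix-balanced flows.** We route the commodities one at a time, pricing each arc exponentially in its current load. For this to work, a tree must rarely place a large load on an expensive arc. Linear programming duality turns the prices into an ordering of the vertices. It then suffices that, on each prefix cut of this ordering, large loads are exponentially rare *relative to the demand in that prefix*. We call such a flow prefix-balanced (Definition 3.1).

**Theorem 3.** *Let $y$ be an acyclic single-commodity flow that sends at most one unit out of any vertex, and fix a topological order of its support. In polynomial time one can compute a prefix-balanced confluent flow for the same commodity that uses only arcs in the support of $y$.*

**Maintaining a witness.** We grow the tree from the destination in rounds. Each round adds $O(\log\log n)$ to any load and reduces the bound on the unrouted demand by a factor of about $\log n$. A vertex may join the tree only when the demand preceding it is comparable to that bound. This gives the required tails.

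Within a round, the terminals are sets of arcs that enter the current tree, each carrying at least one unit. Since a pre-terminal sends at most one unit, they satisfy Hall's condition. A terminal that drops below one unit waits and later merges with a neighbor. Flow taken from it in the meantime is credited to a terminal of our choice. We make these choices along a binary hierarchy, so that little flow crosses the boundary of any subtree.

**Sources of the ideas.** The matching, the secondary arcs, the reassignment cycle, and the forced contraction come from [HJKM26]. Their witness is a flow-essential assignment, which guarantees an additive error that the $H_k$ example rules out in general graphs. Our witness is a splittable flow instead. On flows, a cycle shift is closely related to the cycles used in [DGG99, CKL+07]. The duality argument in Section 3 is in the spirit of the reduction from cost rounding to face-preserving rounding in [STVZ25]. Section 5 uses a standard pessimistic estimator [Rag88]. What we add is prefix balance and the hierarchy of terminals that achieves it.

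## 2 Preliminaries

Let $G=(V,E)$ be a simple directed graph with $n\ge3$ vertices and $m$ arcs. All input numbers are rational. We write $(a)_+=\max\{a,0\}$.

A *commodity* consists of a destination $t$ and demands $d(v)\ge0$ for $v\ne t$. A *flow* for it is a function $x:E\to\mathbb R_{\ge0}$ such that nothing leaves $t$, and outflow minus inflow equals $d(v)$ at every $v\neq t$. The outflow of $v$ is its *throughput* $x(v)$. The flow is *confluent* if every vertex has at most one outgoing arc with positive flow. Flows $x_1,\dots,x_q$ have *arc congestion* $\max_e\sum_jx_j(e)$ and *node congestion* $\max_v\sum_jx_j(v)$.

We fix three parameters:
$$\nu=\lceil\log_2n\rceil+2,\qquad h=\min\{h'\in\mathbb Z_{\ge1}:2^{h'}\ge100h'\nu\},\qquad B=80h.$$
Thus $\nu\ge4$, and both $h$ and $B$ are $\Theta(\log\nu)$.

### 2.1 Witnesses, Pre-terminals, and Contraction

Fix a commodity and an acyclic flow for it. Let $v_1,\dots,v_N=t$ be a topological order of its support. We only ever use arcs of this support.

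**Definition 2.1 (Witness).** A *witness* is a flow for the commodity together with a set of *settled* vertices, such that:

1. the settled vertices form an in-tree rooted at $t$, and each of them other than $t$ sends all its flow along its tree arc;
2. every unsettled vertex has throughput at most $1$.

An *entry arc* goes from an unsettled vertex to a settled one, and its tail is a *pre-terminal*. The *remaining demand* is the total demand of the unsettled vertices. It equals the total flow on entry arcs.

The throughput of a settled vertex $v\ne t$ is the demand in its subtree plus the flow on entry arcs into that subtree. Whenever entry flows change, we update the tree arcs accordingly. We delete non-tree arcs with zero flow and unsettled vertices with zero throughput. To *contract* a pre-terminal with only one outgoing arc is to declare it settled.

The algorithm designates a suffix of the order, containing all settled vertices, as *open*. An entry arc is *live* if its tail is open. Every arc leaving an open vertex ends at an open vertex.

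**Lemma 2.2 (Sweeping).** *Let $P$ be the total flow on live arcs. We can settle all open vertices so that every previously settled vertex gains at most $P$ throughput, and every newly settled vertex has throughput at most $P$.*

*Proof.* Take the unsettled open vertices in reverse order. At its turn, a vertex has only settled out-neighbors. Move all its flow to one outgoing arc and contract it. Only flow that passes through unsettled open vertices is rerouted, and there are $P$ units of it. ∎

## 3 Prefix-Balanced Flows

For $i<N$, let $C_i$ be the set of arcs from $\{v_1,\dots,v_i\}$ to $\{v_{i+1},\dots,v_N\}$. Let $D_i=\sum_{a\le i}d(v_a)$, with $D_0=0$. Since all arcs go forward, every flow sends exactly $D_i$ units across $C_i$.

**Definition 3.1 (Prefix balance).** A confluent flow $z$ is *prefix-balanced* if, for every $i<N$ and every integer $s\ge1$,
$$\sum_{e\in C_i}\big(z(e)-sB\big)_+\le2\nu^{1-s}D_i .$$

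We now show that Theorem 3 controls an exponential function of the loads under arbitrary arc lengths. Put $\lambda=\lceil\nu^{1/4}\rceil$ and $\beta=\lambda^2$. Then $2\le\lambda\le\nu/2$ and $\beta=O(\sqrt{\log n})$. Let $\mu$ be the piecewise linear function with breakpoints $\mu(2sB)=\lambda^s$ for $s=0,1,2,\dots$. By convexity,
$$\mu(a)\ge\lambda^{a/(2B)}\qquad\text{for all }a\ge0. \tag{1}$$

**Proposition 3.2 (Rounding against lengths).** *Let $x$ be a single-commodity flow with all throughputs at most $1$, and let $L\ge0$ be arc lengths. In polynomial time one can compute a confluent flow $z$ for the same commodity with*
$$L\cdot z\le2\,L\cdot x\qquad\text{and}\qquad\sum_eL(e)\big(\mu(z(e))-1\big)\le\beta\,L\cdot x .$$

*Proof.* Remove the arcs leaving $t$. Let $y$ minimize $L\cdot y$ among flows with all throughputs at most $2$. An optimal dual solution consists of potentials $\pi$ with $\pi(t)=0$ and prices $p\ge0$ such that
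$$\pi(u)-\pi(v)\le L(u,v)+p(u)\quad\text{for every arc }(u,v),\qquad d\cdot\pi=L\cdot y+2\sum_up(u).$$
The inequality is tight on the support of $y$.

Multiply the inequality by $x(u,v)$ and sum over all arcs. This gives $d\cdot\pi\le L\cdot x+\sum_up(u)$. Hence $\sum_up(u)\le L\cdot x-L\cdot y$, and therefore
$$d\cdot\pi\le2\,L\cdot x. \tag{2}$$

Cancel any cycles in $y$. Every arc $(u,v)$ of the remaining support satisfies $\pi(u)-\pi(v)\ge L(u,v)\ge0$. The support therefore has a topological order $v_1,\dots,v_N=t$ along which $\pi$ is nonincreasing.

Apply Theorem 3 to $y/2$ with this order, and double the result to obtain $z$. For all $i<N$ and $s\geq1$,
$$\sum_{e\in C_i}(z(e)-2sB)_+\le2\nu^{1-s}D_i.$$
The slope of $\mu$ on $[2sB,2(s+1)B]$ is at most $\lambda^{s+1}/(2B)$. Thus $\mu(a)-1\le\sum_{s\ge0}\frac{\lambda^{s+1}}{2B}(a-2sB)_+$, and
$$\sum_{e\in C_i}\big(\mu(z(e))-1\big)\le\frac{D_i}{2B}\Big(\lambda+2\sum_{s\ge1}\lambda^{s+1}\nu^{1-s}\Big)\le\frac{\lambda+4\lambda^2}{2B}D_i\le\frac\beta2D_i. \tag{3}$$

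Let $\delta_i=\pi(v_i)-\pi(v_{i+1})\ge0$. Every arc $e$ in the support satisfies $L(e)\le\sum_{i:e\in C_i}\delta_i$. Also $\sum_i\delta_iD_i=d\cdot\pi$. Consequently $L\cdot z\le\sum_i\delta_iD_i=d\cdot\pi$, and (3) gives
$$\sum_eL(e)\big(\mu(z(e))-1\big)\le\frac\beta2\sum_i\delta_iD_i=\frac\beta2\,d\cdot\pi .$$
Both claims now follow from (2). ∎

## 4 The Polynomial-Time Algorithm for One Destination

In this section we prove Theorem 3. The next lemma describes one round of the algorithm.

**Lemma 4.1 (One round).** *Consider a witness whose remaining demand is at most $R$, where $R\geq1$, and a suffix of open vertices. Suppose that every settled vertex other than $t$ has throughput at most $2^h$. Procedure* Round *settles only open vertices and returns, in polynomial time, a witness such that:*

1. *every previously settled vertex other than $t$ gains at most $B$ throughput;*
2. *every newly settled vertex has throughput at most $B$;*
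3. *the unsettled open vertices have total demand at most $R/(2\nu)$.*

We first deduce the theorem, then present the procedure and prove the lemma.

*Proof of Theorem 3.* Start with the witness $y$ in which only $t$ is settled. Let $D\le n$ be the total demand and put $R_r=D/\nu^r$. Let $r^*$ be the least $r\ge0$ with $R_r\le1$, so $r^*\le\nu$.

For $r=1,\dots,r^*$, let $i_r$ be the largest index with $D_{i_r}\le R_r/2$. Open the vertices after $v_{i_r}$, and run Round with $R=R_{r-1}$. The open suffix only grows from one round to the next. After round $r^*$, open all vertices and sweep. Let $z$ be the resulting confluent flow.

By induction, after round $r$ a vertex settled in round $r'$ has throughput at most $(r-r'+1)B$. This is at most $\nu B\le2^h$, as Lemma 4.1 requires. The remaining demand after round $r$ is at most
$$D_{i_r}+\frac{R_{r-1}}{2\nu}\le R_r .$$

Fix $i<N$ and $s\ge1$. If $v_i$ is not open in any round, then $D_i\le R_{r^*}\le1$, and no arc of $C_i$ carries more than $sB$. Otherwise let $r$ be the first round in which $v_i$ is open. Then $R_r<2D_i$, and none of $v_1,\dots,v_i$ is settled before round $r$.

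Suppose that $r+s-1\le r^*$, and consider the end of round $r+s-1$. Each arc of $C_i$ carries at most $sB$ units of the demand of settled vertices, and the routes of that demand are final. All other demand totals at most $R_{r+s-1}$ and crosses $C_i$ at most once in $z$. Hence
$$\sum_{e\in C_i}(z(e)-sB)_+\le R_{r+s-1}=\nu^{1-s}R_r\le2\nu^{1-s}D_i .$$

If instead $r+s-1>r^*$, then before the final sweep each arc of $C_i$ carries at most $(s-1)B$ units of settled demand. The remaining demand is at most $1$, so the sum is zero. ∎

### 4.1 Round Algorithm

**Groups.** Call the arcs that are live at the start of the round *original*. List them according to a preorder of their heads in the settled tree. The original arcs entering any subtree are then consecutive.

Each arc carries at most one unit. We can therefore cut the list greedily into consecutive *groups* of flow in $[1,2)$, except that the last group may carry less. There are at most $R+1\le2R$ groups. When a pre-terminal is contracted along an arc of a group, its live incoming arcs join that group. Thus every live arc always belongs to exactly one group.

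For a set $A$ of groups, let $\operatorname{pend}(A)$ be the current flow on its live arcs. Let $\operatorname{hold}(A)$ be the current flow on its original arcs, including those that have become tree arcs. We always have $\operatorname{pend}(A)\le\operatorname{hold}(A)$. A contraction does not change $\operatorname{hold}$ and does not increase $\operatorname{pend}$.

**Intervals.** Append empty groups until the number of groups is a multiple of $4^h$. For $0\le j\le2h$, the *intervals of level $j$* are the aligned runs of $2^j$ consecutive groups. An interval of positive level has two *children*, which are *siblings*. Intervals of level $h$ are *zones*, and intervals of level $2h$ are *blocks*.

An interval $I$ is marked *drained* as soon as all its children, if it has any, are drained and $\operatorname{pend}(I)<1$. Marks are permanent. We use two further terms:

- A *terminal* is an undrained interval with no undrained child.
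- An *idle* interval is a drained block, or a drained interval whose sibling is undrained.

Once the marks are up to date, the terminals and idle intervals partition the groups. Every terminal $U$ has $\operatorname{pend}(U)\ge1$, and every undrained interval contains a terminal.

**Sponsors.** Each idle block needs a *partner*, which is an undrained zone. A zone serves at most one block during the whole round, and it serves until it is drained. We assign to each live arc $e$ a terminal $\rho(e)$, its *sponsor*:

- If $e$ belongs to a terminal, then $\rho(e)$ is that terminal.
- If $e$ belongs to an idle interval that is not a block, then $\rho(e)$ is any terminal inside its sibling.
- If $e$ belongs to an idle block, then $\rho(e)$ is any terminal inside its partner.

> **Procedure Round**
>
> 1. Form the groups and intervals. If there are no live arcs, return.
> 2. Update the drained marks. If all blocks are drained, go to line 5.
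> 3. Give each idle block without a partner an undrained zone that has never been a partner. If this is impossible, go to line 5.
> 4. Choose sponsors, perform one step of Lemma 4.2, and go to line 2.
> 5. If there is only one block, sweep the open vertices. Return the witness.

### 4.2 Correctness of the Algorithm

A *transfer* decreases the flow on a live arc $e$ and increases the flow on a live arc of $\rho(e)$ by the same amount. The next lemma is the flow version of the deletion step of [HJKM26].

**Lemma 4.2 (Contract or delete).** *At line 4, one of the following can be done in polynomial time:*

1. *contract a pre-terminal along a live arc of some terminal;*
2. *change the witness so that an arc is deleted, where the change on entry arcs is a sum of transfers.*

*Proof.* Any $k$ terminals carry at least $k$ units on their live arcs, and each pre-terminal sends at most one unit. These arcs therefore have at least $k$ distinct tails. By Hall's theorem, we can choose a live arc $a_U$ in each terminal $U$ so that the tails $p_U$ are distinct. If some $p_U$ has no other outgoing arc, we contract it.

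Otherwise, choose a *secondary arc* $b_U\ne a_U$ leaving each $p_U$. Starting with $b_U$, follow arcs of positive flow until a settled vertex is reached. Let $Q_U$ be this path and let $e_U$ be its last arc. All vertices of $Q_U$ are open, so $e_U$ is live.

Form the *reassignment graph* on the terminals, with an arc $U\to\rho(e_U)$ for every $U$. Every terminal has out-degree one, so this graph contains a cycle, possibly a loop. For every $U$ on the cycle, add $\varepsilon$ to $a_U$ and subtract $\varepsilon$ along $Q_U$. After updating the tree arcs, flow conservation holds, and no unsettled vertex gains throughput. Pairing the decrease on $e_U$ with the increase on $a_{\rho(e_U)}$ expresses the change on entry arcs as a sum of transfers.

Since the $p_U$ are distinct, no secondary arc is among the arcs $a_U$. The secondary arcs of the cycle therefore strictly lose flow. Take the largest $\varepsilon$ that keeps all non-tree flows nonnegative. Some non-tree arc reaches zero and is deleted. ∎

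Each execution of line 4 removes an arc or settles a vertex, so Round terminates. It never changes the flow leaving a vertex that is not open.

A transfer between groups changes $\operatorname{hold}$ and $\operatorname{pend}$ by the same amount. It is either *internal* to a terminal, or an *export* from an idle interval to a terminal. We bound the exports first.

**Lemma 4.3 (Exports).** *Each interval exports less than one unit while it is idle. At most one of two siblings is ever idle. Each zone receives less than one unit in total from idle blocks.*

*Proof.* An interval other than a block is idle from the time it is drained until its sibling is drained. A block stays idle once drained. In both cases its pending flow starts below $1$, and it receives no transfer while idle. This gives the first two statements. The third follows because a zone is the partner of at most one block. ∎

For an interval $U$ that is a terminal at some time, let $\operatorname{budget}(U)$ be its pending flow when it becomes a terminal, plus all exports it receives while it is one.

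**Lemma 4.4 (Budgets).** *For every group $\gamma$, the budgets of the intervals containing $\gamma$ sum to at most $6h+3$. While $U$ is a terminal, $\operatorname{pend}(U)\le\operatorname{budget}(U)$. Moreover, the net amount moved into any subset of its groups by its internal transfers is at most $\operatorname{budget}(U)$.*

*Proof.* There are $2h+1$ intervals containing $\gamma$. Each has pending flow below $2$ when it becomes a terminal. At level zero this holds by construction. At higher levels, both children have pending flow below $1$ at that moment.

An export to one of these intervals comes either from an idle sibling of one of them, or from the block whose partner is the zone of $\gamma$. By Lemma 4.3, these exports total at most $2h+1$. The budgets thus sum to at most $2(2h+1)+(2h+1)=6h+3$.

The pending flow of a terminal increases only through exports, which proves the second statement. For the third, let $A$ be a subset of the groups of $U$. The pending flow of $U\setminus A$ stays nonnegative. Its net internal transfer to $A$ is therefore at most its initial pending flow plus the exports it receives. ∎

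The following bound applies to every run of consecutive groups, whether or not it is an interval.

**Lemma 4.5 (Gain of a run).** *Let $A$ be a run of consecutive groups that meets $k$ zones. Before line 5, $\operatorname{hold}(A)$ increases by at most $16h+6+k$.*

*Proof.* An interval with groups both inside and outside $A$ must contain the first or the last group of $A$. We consider the three kinds of transfer.

- Internal transfers affect $\operatorname{hold}(A)$ only if the terminal is such an interval. By Lemma 4.4, their net contribution is at most $2(6h+3)$.
- An export between siblings can enter $A$ from outside only if their parent is such an interval. There are at most $4h$ such parents. By Lemma 4.3, each accounts for less than one unit.
- Exports from idle blocks contribute at most $k$, again by Lemma 4.3.

Adding these bounds proves the claim. ∎

### 4.3 Proof of Lemma 4.1

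**Throughputs.** Consider the moment when line 5 is reached. By Lemma 4.5, every group $\gamma$ has
$$\operatorname{hold}(\gamma)\le2+(16h+7)=16h+9 .$$
A newly settled vertex sends all its flow through a single original arc, so its throughput is at most $16h+9$.

Let $v\ne t$ be previously settled. Its throughput changes only through the original arcs that enter its subtree. These arcs form a run $A$ of whole groups, together with parts of at most two further groups. Initially they carry at most $2^h$ units. Hence $A$ has at most $2^h+1$ groups and meets at most two zones. The throughput of $v$ therefore increases by at most
$$(16h+8)+2(16h+9)=48h+26 .$$

If there is only one block, line 5 is reached only when that block is drained. The live arcs then carry less than one unit, so the sweep adds less than $1$ to these bounds by Lemma 2.2. Since $48h+27\le B$, items 1 and 2 follow.

**Remaining demand.** With one block, the sweep settles every open vertex and item 3 is immediate. Suppose that there are $b\ge2$ blocks. There are then more than $4^h$ nonempty groups, and at most $2R$ of them, so $b\le4R/4^h$.

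At line 5, at most $b$ zones are undrained. This is clear if all blocks are drained. Otherwise line 3 failed, so every undrained zone is currently the partner of an idle block, and each block has at most one partner. By Lemma 4.5, every undrained zone $Z$ satisfies
$$\operatorname{pend}(Z)\le\operatorname{hold}(Z)\le2\cdot2^h+16h+7\le3\cdot2^h .$$

Every drained zone lies inside an idle interval or a terminal of level at least $h$. There are at most $2^hb$ such intervals. Each has pending flow at most $6h+3$, by the definition of an idle interval or by Lemma 4.4. The total flow on live arcs is thus at most
$$(6h+6)\,2^hb\le\frac{48h}{2^h}R\le\frac R{2\nu}.$$
All demand of unsettled open vertices enters the tree through live arcs. This proves item 3. The running time is checked in Section 5.3. ∎

## 5 Generalized Algorithm for Many Destinations

Theorem 1 follows directly from Theorem 2.

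*Proof of Theorem 1.* For arc congestion, find splittable flows $x_1,\dots,x_q$ that minimize $C$ subject to
$$\sum_jx_j(e)\le C\quad(e\in E),\qquad x_j(v)\le C\quad(v\in V,\ 1\le j\le q).$$
In a confluent flow, the throughput of a vertex lies on a single arc. Every confluent solution therefore satisfies these constraints with $C$ equal to its arc congestion, and the linear program is a relaxation. Assuming that some demand is positive, scale so that $C=1$. Theorem 2 gives arc congestion $O(\log n)$.

For node congestion, replace each vertex $v$ by an arc $(v^-,v^+)$ and each arc $(u,v)$ by $(u^+,v^-)$. Place the demands and destinations at the vertices $v^-$. Confluent flows in the two graphs correspond, and arc congestion in the new graph equals node congestion in the old one. ∎

### 5.1 RouteAll Algorithm

Let $K=\sum_jc\cdot x_j$. If $K>0$, put $\hat c=c/K$. If $K=0$, delete all arcs of positive cost, which no $x_j$ uses, and put $\hat c=0$.

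> **Procedure RouteAll**
>
> 1. Set $w(e)=1/m$ for every arc $e$.
> 2. For $j=1,\dots,q$:
>    - set $u(e)=w(e)/(1+3\beta x_j(e))$ and $L(e)=\beta u(e)+\hat c(e)$ for every arc $e$;
>    - obtain $z_j$ by applying Proposition 3.2 to $x_j$ and $L$;
>    - replace $w(e)$ by $u(e)\,\mu(z_j(e))$ for every arc $e$.
> 3. Return $z_1,\dots,z_q$.

### 5.2 Correctness of the Generalized Algorithm

*Proof of Theorem 2.* Consider iteration $j$, and let $w'$ be the weights after it. Since $u\le L/\beta$ and $\hat c\le L$, Proposition 3.2 gives
$$\sum_eu(e)\big(\mu(z_j(e))-1\big)+\hat c\cdot z_j\le3\,L\cdot x_j=3\beta\,u\cdot x_j+3\,\hat c\cdot x_j .$$
Adding $\sum_eu(e)$ to both sides yields
$$\sum_ew'(e)+\hat c\cdot z_j\le\sum_ew(e)+3\,\hat c\cdot x_j .$$
Summing over all iterations, the final weights satisfy
$$\sum_ew(e)+\sum_j\hat c\cdot z_j\le1+3\sum_j\hat c\cdot x_j\le4 .$$

This proves the cost bound, and it shows that $w(e)\le4$ for every arc $e$. By (1) and the update rule,
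$$\lambda^{\sum_jz_j(e)/(2B)}\le\prod_j\mu(z_j(e))\le4m\prod_j\big(1+3\beta x_j(e)\big)\le4m\exp\Big(3\beta\sum_jx_j(e)\Big).$$
Taking logarithms,
$$\sum_jz_j(e)\le\frac{2B}{\ln\lambda}\Big(\ln(4m)+3\beta\sum_jx_j(e)\Big).$$
Both $B$ and $\ln\lambda$ are $\Theta(\log\nu)$, while $\beta=O(\sqrt{\log n})$ and $m\le n^2$. The load bound follows. ∎

### 5.3 Running Time Analysis

For each commodity, we solve one linear program and run at most $\nu$ rounds. A round has $O(n+4^h)$ intervals, and $4^h$ is polylogarithmic in $n$. Over all rounds, Lemma 4.2 is applied at most $n+m$ times. Each application needs one bipartite matching and at most $n$ path searches.

It remains to bound the sizes of the numbers. In a cycle shift, every non-tree arc changes by an integer multiple of $\varepsilon$ of absolute value at most $n\varepsilon$. The value of $\varepsilon$ is therefore a current arc flow divided by an integer at most $n$. Each of the at most $m$ shifts multiplies the common denominator by at most $n$, so the witness has polynomial encoding length throughout.

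Finally, each $z_j(e)$ is a sum of input demands and is at most $n$. Every weight $w(e)$ is thus a product of at most $2q+1$ rationals of polynomial length. The whole algorithm is deterministic and runs in polynomial time.
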